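\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Div}{div}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp nodal length for rough potentials]{Sharp nodal length estimates on surfaces for Schr\"odinger operators with rough potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper concerns real solutions $u\not\equiv0$ of the semiclassical Schr\"odinger equation on a smooth closed connected Riemannian surface $(M,g)$:
\begin{equation}\label{eq:sch}
(-h^2\Delta_g+V(x)-E)u=0,\qquad |E|\le1 .
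\end{equation}
The potential belongs to the class $\mathcal V_\omega$ of measurable functions $V:M\to[-1,1]$ with
\[ |V(x)-V(y)|\le\omega(\dist(x,y)). \]
Here $\omega:(0,\infty)\to(0,2]$ is any nondecreasing function such that $\omega(t)/t$ is nonincreasing. We do not require $\omega(0+)=0$, and $\omega\equiv2$ gives all potentials bounded by $1$.

For real analytic $g$ and $V$, Jin \cite{J} proved in every dimension that the nodal set $\{u=0\}$ has measure at most $Ch^{-1}$. Like Donnelly and Fefferman \cite{D-F} in the case $V=0$, he continues $u$ into the complex domain. For $V\in\mathcal V_\omega$ we prove that
\begin{equation}\label{eq:main}
\mathcal H^1(\{u=0\})\le C\,\frac{\Lambda(h)}{h},\qquad
\Lambda(h)=\Big(1+\int_h^1\frac{\omega(t)}{t}\,dt\Big)^{1/2},
\end{equation}
and that \emph{this is the exact order for every $\omega$} (Theorems \ref{th:nodal} and \ref{th:ex}). For potentials that are merely bounded, the result reads
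\begin{equation}\label{eq:bounded}
|\Delta_gu|\le\lambda|u|\quad\Longrightarrow\quad\mathcal H^1(\{u=0\})\le C\sqrt{\lambda\log\lambda}
\end{equation}
for large $\lambda$, and the logarithmic factor cannot be reduced. It also follows that the bound $Ch^{-1}$ holds for all $V\in\mathcal V_\omega$ if and only if $\omega$ satisfies the Dini condition $\int_0^1\omega(t)\,dt/t<\infty$. In particular it fails, on every surface, for some continuous potential independent of $h$.

For $V=0$ and $\lambda=Eh^{-2}$, the bound $C\sqrt\lambda$ is the upper half of Yau's conjecture. The lower half on surfaces is due to Br\"uning \cite{Br}, and it shows that \eqref{eq:main} is sharp in the Dini case. On smooth surfaces the upper bound $C\lambda^{3/4}$ of \cite{D-F2}, \cite{D} was improved in \cite{L-M}, and the conjectured bound was obtained in the recent preprint \cite{O1}. In higher dimensions there is a polynomial bound \cite{L}, while the conjectured one fails for some smooth metrics \cite{O2}. We know of no earlier nodal bound of the right order for bounded potentials.

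Section \ref{sec:mp} contains the tool that takes the place of analytic continuation: a maximum principle for $\log|u|$ against harmonic weights with large gradient. We show that $u$ is close to a plane wave wherever it touches such a weight. Near those points an amplitude built from $u$ satisfies a quasilinear conservation law, and we correct the weight so that it solves the same equation. Applying the maximum principle to $u_{x_1}-iu_{x_2}$ and recovering $u$ by integration along rays is an idea from the model problem of Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN}. The amplitude is a classical $P$-function, see \cite{Sp}.

In Section \ref{sec:dp} we deduce tunneling and doubling estimates with exponent $\Lambda(h)/h$. Carleman estimates give the exponent $h^{-1}$ for $C^1$ potentials \cite{B-C} and $h^{-4/(3+\alpha)}$ for $C^\alpha$ potentials \cite{V}. For bounded real potentials on surfaces, the exponent $h^{-1}\sqrt{\log(1/h)}$ for tunneling and vanishing order is the theorem of \cite{LMNN}; see also \cite{C}. Kukavica and Xu \cite{K-X} showed that this bound for the vanishing order is sharp.

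Section \ref{sec:ns} proves \eqref{eq:main}. As in \cite{D-F2}, \cite{NPS}, \cite{R}, the nodal length is controlled by the mean growth of $u$ on small squares. We estimate this mean through subharmonic limits of rescaled logarithms. That device is classical, we believe it also underlies \cite{O1}, and we claim no novelty for it. Our maximum principle gives information only where the gradient is large, a situation studied for elliptic equations in \cite{I-S}. The examples are built in Section \ref{sec:ex}, from a rational function with poles on a Cantor-like set and a quasiconformal change of variables.

\section{A Maximum Principle for Real Solutions}\label{sec:mp}
All constants in this section are absolute. We identify vectors in $\mathbb R^2$ with complex numbers, write $p\cdot x$ for the real scalar product, put $B_r=B(0,r)$, and denote averages by $\Av$. A function $\eta\ge0$ is called \emph{regular} if it is nondecreasing and $\eta(s)/\sqrt s$ is nonincreasing.

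\begin{thm}\label{th:mp}
There are $\gamma,C>0$ with the following property. Let $R\ge1/\gamma$ and let $u$ be a real solution of $\Delta u=\nu u$ in $B_{4R}$, where $\nu$ is real and
\begin{equation}\label{eq:nu}
|\nu|\le\delta,\qquad|\nu(x)-\nu(y)|\le\eta(|x-y|),\qquad\eta\text{ regular}.
\end{equation}
Assume $\delta+\int_1^R\eta(s)\,ds/s\le\gamma$. Let $\varphi$ be a harmonic polynomial of degree at most two with $|\nabla\varphi(0)|=1$ and $t:=R|\nabla^2\varphi|\le\gamma$. Then
\[
(\log|u|-\varphi)(0)\le\sup_{R/2\le|x|\le2R}(\log|u|-\varphi)+CR\big(\delta t+\eta(R)+R^{-1/2}\big).
\]
\end{thm}

\subsection{Plane waves}
Fix $0\le\rho\in C_0^\infty(B_1)$ with integral one and let $\tilde\nu=\nu*\rho$, so that $|\nu-\tilde\nu|+|\nabla\tilde\nu|\le C\eta(1)$. Recall that $u\in W^{2,4}_{\rm loc}\subset C^1$, and put
\[
A=u_{x_1}-iu_{x_2},\qquad P=|A|^2-\tilde\nu u^2,\qquad\Theta=\tfrac12\log\max(P,u^2/4).
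\]
Then $2\bar\partial A=\nu u$. Since $u$ is real, $|A|=|\nabla u|$, and therefore
\begin{equation}\label{eq:theta}
|u|\le2e^\Theta,\qquad|\nabla u|\le(1+2\delta)e^\Theta .
\end{equation}
For a small constant $\nu_0$ let $\sigma(\nu_0,p)=\big(1-\nu_0/\max(|p|^2,\frac14)\big)^{1/2}$. When $|p|>\frac12$ we call
\[
w=\frac{e^{p\cdot x}}{\sigma|p|}\cos\theta,\qquad\theta=\sigma\,(ip)\cdot x+\alpha,\quad\sigma=\sigma(\nu_0,p),\quad\alpha\in\mathbb R,
\]
a plane wave of slope $p$. With $A_w=w_{x_1}-iw_{x_2}$, it satisfies
\begin{equation}\label{eq:pw}
\Delta w=\nu_0w,\qquad A_w=\frac{\bar p\,e^{p\cdot x}}{\sigma|p|}(\cos\theta+i\sigma\sin\theta),\qquad|A_w|^2-\nu_0w^2=e^{2p\cdot x}.
\end{equation}

\begin{lem}\label{le:rig}
Let $\delta,\epsilon>0$ be sufficiently small. Suppose that $\Delta u=\nu u$ in $B_{2\epsilon^{-1/4}}$, with \eqref{eq:nu} and $\eta(1)\le\epsilon$. Suppose also that $\frac34\le|p|\le\frac54$ and
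\[
\Theta(0)=0,\qquad\Theta(x)\le p\cdot x+\epsilon(1+|x|^2)\quad\text{for }|x|\le\epsilon^{-1/4}.
\]
Then $\|u-w\|_{W^{2,4}(B_5)}\le C\epsilon$ for a plane wave $w$ of slope $p$ with $\nu_0=\tilde\nu(0)$.
\end{lem}

\begin{proof}
Integrating $\nabla u$ from $-10p/|p|$ to $0$ and using \eqref{eq:theta}, we get
\[ |u(0)|\le e^{101\epsilon}\big(2e^{-7}+\tfrac43(1+2\delta)\big)<2. \]
Hence $P(0)=1$ and $A(0)\ne0$. Choose $\alpha$ so that $H=A/A_w$ is positive at $0$, and put
\[ d(x)=e^{-p\cdot x}\big(|u-w|+|A-A_w|\big). \]
For $|x|\le\epsilon^{-1/4}$ we have $d\le C$ and $|H-1|\le2d$. We also have the identities
\[
2\bar\partial H=\frac{\nu uA_w-\nu_0wA}{A_w^2},\qquad
|H|^2-1=\frac{P-e^{2p\cdot x}+\tilde\nu u^2-\nu_0w^2}{|A_w|^2}.
\]
Together with $2\Re(H-1)\le|H|^2-1$, they give
\begin{equation}\label{eq:H}
\max\big(|\bar\partial H|,\Re(H-1)\big)\le C\big(\delta d+\epsilon(1+|x|^2)\big),\qquad|H(0)-1|\le C\delta d(0).
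\end{equation}

Let $r\ge10$ be a constant to be chosen, let $k_*=\lfloor\epsilon^{-1/4}/r\rfloor$, and put $a_k=\sup_{B_{kr}}d$ for $1\le k\le k_*$. Take $|x|\le kr$ with $0\le k\le k_*-4$. On $B(x,4r)$, subtract from $H-1$ the Cauchy transform of $\bar\partial H$, which is bounded by $Cr\sup_{B(x,4r)}|\bar\partial H|$. The Borel--Carath\'eodory inequality for the holomorphic remainder gives
\[
\sup_{B(x,2r)}|H-1|\le3|H(x)-1|+Cr\delta a_{k+4}+Cr^3(k+4)^2\epsilon .
\]
For $y\in B(x,r)$ we integrate $|\nabla(u-w)|=|A_w||H-1|$ from $y-rp/|p|$ to $y$ and find
\[
e^{-p\cdot y}|u-w|(y)\le e^{-r/2}a_{k+4}+C\sup_{B(x,2r)}|H-1| .
\]
Consequently, with $C_1\ge1$ independent of $r$,
\[
a_{k+1}\le C_1a_k+(Cr\delta+e^{-r/2})a_{k+4}+Cr^3(k+4)^2\epsilon .
\]
By the last inequality in \eqref{eq:H}, this holds for $k=0$ with $a_0=0$.

Fix $r$ large, and then take $\delta$ so small that $(Cr\delta+e^{-r/2})(4C_1)^3\le\frac14$. Let $s=\max_k(4C_1)^{-k}a_k$. If the maximum occurs at some $k\le k_*-3$, then $s\le s/2+C\epsilon$. Otherwise $s\le C(4C_1)^{3-k_*}\le C\epsilon$. In both cases $a_1\le C\epsilon$. Thus $u-w$ and $\Delta(u-w)$ are $O(\epsilon)$ on $B_{10}$, and interior elliptic estimates finish the proof.
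\end{proof}

\subsection{A conservation law}
Put $\mathcal A(x,p)=\sigma(\tilde\nu(x),p)\,p$. The map $p\mapsto\mathcal A(x,p)-p$ has Lipschitz constant $C\delta$, and $|\mathcal A(x,p)-\mathcal A(y,p)|\le C\eta(|x-y|)$ for all $p$.

Let $\Omega$ be the open set of points $x$ such that $P>u^2/4$ on $\overline{B(x,1)}$ and $q:=\rho*\nabla\Theta$ satisfies $|q(x)|>\frac12$. On $\Omega$ we have $A\ne0$, and we define
\[
\kappa=\arg\frac{\Re(qA)+i\,\sigma(\tilde\nu,q)^{-1}\Im(qA)}{qA},\qquad
b_0=-i\nabla(\arg A+\kappa)-\mathcal A(x,\nabla\Theta).
\]
The fraction is close to $1$ and $\kappa$ is its principal argument. A rotated gradient has no divergence, so
\begin{equation}\label{eq:cons}
\Div\big(\mathcal A(x,\nabla\Theta)+b_0\big)=0\quad\text{in }\Omega .
\end{equation}
Neither $\Omega$ nor $b_0$ changes when $u$ is multiplied by a positive constant. The factor $\delta$ in the next estimate is what will close the argument.

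\begin{lem}\label{le:b}
Under the assumptions of Lemma \ref{le:rig}, $B_3\subset\Omega$ and
\[ \|b_0\|_{L^4(B_3)}\le C_2(\delta\epsilon+\eta(1)),\qquad C_2\ge1. \]
\end{lem}

\begin{proof}
We have $w^2\le2e^{2p\cdot x}$. By Lemma \ref{le:rig} and \eqref{eq:pw}, it follows that $P>u^2/4$ on $B_5$ and
\[ \|\nabla\Theta-p\|_{L^4(B_4)}+\|q-p\|_{C^1(B_3)}\le C\epsilon . \]
In particular $B_3\subset\Omega$. The equation $2\bar\partial\log A=\nu u/A$ says that $-i\nabla\arg A=\nabla\log|A|-\nu u/A$. Hence
\begin{equation}\label{eq:b}
b_0=-\tfrac12\nabla\log\Big(1-\frac{\tilde\nu u^2}{|A|^2}\Big)-i\nabla\kappa-\frac{\nu u}{A}-\big(\mathcal A(x,\nabla\Theta)-\nabla\Theta\big).
\end{equation}
For the plane wave $w$ and the constant potential $\nu_0$, formula \eqref{eq:pw} shows that $\nabla\Theta=q=p$ and $\nabla(\arg A+\kappa)=i\sigma p$. So in that case $b_0=0$.

The logarithm in \eqref{eq:b} and $\kappa$ both have the form $\tilde\nu f(\tilde\nu,u,A,q)$, with $f$ smooth on the relevant compact range. On $B_3$, the triple $(u,A,q)$ differs from $(w,A_w,p)$ by $O(\epsilon)$ in $W^{1,4}$, while $\nu-\nu_0$, $\tilde\nu-\nu_0$ and $\nabla\tilde\nu$ are $O(\eta(1))$. So each of the first three terms in \eqref{eq:b} differs from its value for $(w,\nu_0)$ by $O(\delta\epsilon+\eta(1))$ in $L^4$. The same holds for the last term by the Lipschitz bounds for $\mathcal A$.
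\end{proof}

\subsection{Proof of Theorem \ref{th:mp}}
Put
\[ \epsilon=2C_2\eta(1)+R^{-1/2},\qquad\epsilon'=\delta t+\eta(R)+\epsilon . \]
Since $\eta(1)\log R\le\gamma$ and $\eta(R)\le C\gamma$, both $\epsilon\log R$ and $\epsilon'$ tend to $0$ with $\gamma$. Tile the plane by closed unit squares. Let $b=b_0$ on each square that lies in $\Omega$ and on which $\|b_0\|_{L^4}\le\epsilon$, and let $b=0$ elsewhere. Then $(\Av|b|^4)^{1/4}\le C\epsilon$ on every disc of radius at least $1$.

\smallskip
\emph{Step 1: the corrected weight.} The contraction principle in $\varphi+H_0^1(B_{3R})$ gives a solution $\psi$ of
\begin{equation}\label{eq:psi}
\Div\big(\mathcal A(x,\nabla\psi)+b\big)=0\ \text{ in }B_{3R},\qquad\psi=\varphi\ \text{ on }\partial B_{3R}.
\end{equation}
We can always write $\mathcal A(x,p)-\mathcal A(x,p')=(I+\mathcal B)(p-p')$ with a matrix $|\mathcal B|\le C\delta$. As $\varphi$ is harmonic, $v=\psi-\varphi$ therefore solves a linear equation
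\begin{equation}\label{eq:lin}
\Div\big((I+\mathcal B(x))\nabla v+f\big)=0
\end{equation}
with $f=\mathcal A(x,\nabla\varphi)-\nabla\varphi-\mathcal A(0,\nabla\varphi(0))+\nabla\varphi(0)+b$. Here $(\Av_{B_{3R}}|f|^4)^{1/4}\le C\epsilon'$. By the energy inequality and the De Giorgi--Moser estimates \cite[Theorems 8.16, 8.24]{G-T}, $\psi$ is continuous and
\begin{equation}\label{eq:close}
R^{-1}\sup_{B_{3R}}|\psi-\varphi|+\big(\Av_{B_{3R}}|\nabla\psi-\nabla\varphi|^2\big)^{1/2}\le C\epsilon'.
\end{equation}

\smallskip
\emph{Step 2: $\psi$ is nearly affine at unit scale.} Fix $x_0\in\overline{B_R}$. For $r\le R$ let $p_r$ be the mean of $\nabla\psi$ on $B(x_0,r)$, and let $Y(r)^2$ be the mean of $|\nabla\psi-p_r|^2$ there. Then $Y(R)+|p_R-\nabla\varphi(0)|\le C(t+\epsilon')$.

For $1\le r\le R$, compare $\psi$ with the harmonic function that has the same values on $\partial B(x_0,r)$. By \eqref{eq:psi}, their gradients differ in quadratic mean by at most $C(\delta Y(r)+\eta(r)+\epsilon)$. Hence for $\vartheta\le\frac12$,
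\[
Y(\vartheta r)\le C(\vartheta+\delta/\vartheta)Y(r)+C\vartheta^{-1}(\eta(r)+\epsilon).
\]
Choose $\vartheta$ and then $\gamma$ so that the first coefficient is at most $\vartheta^{3/4}$. Iterating and using the regularity of $\eta$, we obtain
\[
Y(r)\le C\big((r/R)^{1/2}Y(R)+\eta(r)+\epsilon\big)\le C\epsilon\sqrt r,\qquad1\le r\le R .
\]
Summing the first inequality over dyadic radii gives
\[
|p_1-\nabla\varphi(0)|\le C\Big(t+\epsilon'+\int_1^R\eta(s)\frac{ds}s+\epsilon\log R\Big)\le\frac14 .
\]
Summing the second gives $|p_r-p_1|\le C\epsilon\sqrt r$. On $B(x_0,r)$ the function $\psi-p_1\cdot x$ solves an equation \eqref{eq:lin} with $(\Av|f|^4)^{1/4}\le C\epsilon\sqrt r$. The Poincar\'e inequality and local boundedness \cite[Theorem 8.17]{G-T} now yield, with $C_3\ge1$,
\begin{equation}\label{eq:flat}
|\psi(x_0+x)-\psi(x_0)-p_1\cdot x|\le C_3\epsilon(1+|x|^2),\qquad|x|\le R/2 .
\end{equation}

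\smallskip
\emph{Step 3: the contact point.} We may assume $u(0)\ne0$. Among the maximum points of $\Theta-\psi$ on $\overline{B_R}$, let $x_0$ be one farthest from the origin. Suppose that $|x_0|\le3R/4$. Note that $(C_3\epsilon)^{-1/4}\le R^{1/8}\le R/4$. By \eqref{eq:flat}, a multiple of $u$ satisfies the assumptions of Lemma \ref{le:rig} at $x_0$, with $p_1$ and $C_3\epsilon$ in place of $p$ and $\epsilon$. Lemma \ref{le:b} gives
\[ \|b_0\|_{L^4(B(x_0,3))}\le C_2C_3\delta\epsilon+C_2\eta(1)\le\epsilon . \]
So $b=b_0$ near $x_0$. By \eqref{eq:cons} and \eqref{eq:psi}, $\Theta-\psi$ solves an equation \eqref{eq:lin} with $f=0$ near $x_0$. By the strong maximum principle \cite[Theorem 8.19]{G-T} it is constant there, which contradicts the choice of $x_0$.

Hence $3R/4<|x_0|\le R$. Finally $|u(0)|\le2e^{\Theta(0)}$ and $e^{\Theta(x_0)}\le C\sup_{B(x_0,1)}|u|$, so the theorem follows from \eqref{eq:close}.\qed

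\section{Doubling property}\label{sec:dp}
From here on, constants may depend on $(M,g)$ and $\omega$, and $h$ is sufficiently small.

\begin{thm}\label{th:dp}
Let $V\in\mathcal V_\omega$ and let $u$ solve \eqref{eq:sch}. For $x\in M$ and $h^2\le r\le\frac12$,\\
(i) (Tunneling) $\ \sup_{B(x,r)}|u|\ge r^{C\Lambda(h)/h}\sup_M|u|$;\\
(ii) (Doubling) $\ \sup_{B(x,2r)}|u|\le e^{C\Lambda(h)/h}\sup_{B(x,r)}|u|$.
\end{thm}

\subsection{The equation in a chart}
The function $\omega^*(t)=\sup_{a\ge1}a^{-1/2}\omega(at)$ is regular, and
\[ \omega(t)\le\omega^*(t)\le\sum_{j\ge0}2^{-j/2}\omega(2^{j+1}t). \]
Replacing $\omega$ by $\omega^*$ thus changes $\Lambda$ by a bounded factor, and in Sections \ref{sec:dp} and \ref{sec:ns} we assume that $\omega$ is regular. We use isothermal coordinates centered at an arbitrary point, obtained by translation from a finite atlas. After $h$ is multiplied by a constant, the equation becomes
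\begin{equation}\label{eq:loc}
h^2\Delta u=Wu\ \text{ near }\overline{B_1},\qquad|W|\le1,\quad|W(x)-W(y)|\le\omega(|x-y|).
\end{equation}
Put $N_0=\Lambda(h)/h$ and $\Phi=\log|u|$. For $N\ge N_0$ we have
\begin{equation}\label{eq:small}
\frac{\Lambda(1/N)^2}{(Nh)^2}\le\frac{\Lambda(h)^2+2\log(Nh)}{(Nh)^2}\le\frac{3N_0}N .
\end{equation}
Dilation by the factor $N$ turns \eqref{eq:loc} into \eqref{eq:nu} with $\delta=(Nh)^{-2}$ and $\eta(s)=\delta\omega(s/N)$. By \eqref{eq:small}, Theorem \ref{th:mp} takes the following form. Suppose that $B(x_0,4r)\subset B_1$, and that $\varphi$ is a harmonic polynomial of degree at most two with $N:=|\nabla\varphi(x_0)|\ge C(N_0+1/r)$ and $r|\nabla^2\varphi|\le\gamma N$. Then
\begin{equation}\label{eq:mp}
(\Phi-\varphi)(x_0)\le\sup_{r/2\le|x-x_0|\le2r}(\Phi-\varphi)+C\frac{r^2|\nabla^2\varphi|}{(Nh)^2}+CNr\,\varepsilon_N(r),
\end{equation}
where
\[ \varepsilon_N(r)=(Nh)^{-2}\omega(r)+(Nr)^{-1/2}. \]

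\subsection{Proof of Theorem \ref{th:dp}}
Let $m(s)=\max_{|z|\le e^s}\Phi$ and $T=3\log(1/h)$. Put $N=C_4N_0+m(0)-m(-2)$, with $C_4$ large. We claim that
\begin{equation}\label{eq:3c}
m(a+2)-m(a+1)\le4N,\qquad-T\le a\le-2 .
\end{equation}
Choose $\chi$ on $[-T,0]$ with $\chi'(s)=N\big(2-\frac12e^s-\frac{s+T}{2T}\big)\in[N,2N]$, and let $s_0$ maximize $m-\chi$ on $[a,0]$. On $[-1,0]$ this function is smaller than at $-2$, so $s_0<-1$.

Suppose that $s_0\ge a+1$. As $\chi$ is strictly increasing, $m(s_0)=\Phi(e^{\zeta_0})$ for some $\zeta_0$ with real part $s_0$. For a small constant $c>0$ put
\[ k=cN(e^{s_0}+1/T),\qquad\varphi(\zeta)=\chi'(s_0)\Re(\zeta-\zeta_0)-k\Re\big((\zeta-\zeta_0)^2\big). \]
Since $\chi''\le-4k$ on $[s_0-1,s_0+1]$,
\[ \Phi(e^\zeta)-\varphi(\zeta)\le\Phi(e^{\zeta_0})-k|\zeta-\zeta_0|^2,\qquad|\zeta-\zeta_0|\le1 . \]
On this disc $u(e^\zeta)$ has the potential $|e^{2\zeta}|W(e^\zeta)$. It is bounded by $Ce^{2s_0}$ and has modulus of continuity $Ce^{2s_0}\omega$. We dilate by $\chi'(s_0)$ and apply Theorem \ref{th:mp} with $\delta=Ce^{2s_0}(Nh)^{-2}$. This gives
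\[ k\le C\delta k+CN(\delta+N^{-1/2}), \]
which is false if $C_4$ is large and $h$ is small. So $s_0<a+1$. Then $m(a+2)-\chi(a+2)\le m(a+1)-\chi(a)$, and \eqref{eq:3c} follows.

Normalize $\sup_M|u|=1$ and fix a small radius $r_0$. By \eqref{eq:3c}, if $\sup_{B(x,2r_0)}|u|\ge e^{-N_1}$, then $\sup_{B(x,r_0)}|u|\ge e^{-C(N_0+N_1)}$. Following a chain of boundedly many balls from a maximum point of $|u|$, we get $\sup_{B(x,r_0)}|u|\ge e^{-CN_0}$ for every $x$. Thus $N\le CN_0$ in every chart. Now \eqref{eq:3c} gives (ii), and iterating it gives (i).\qed

\section{Nodal Sets for Rough Potentials}\label{sec:ns}
Squares are closed, $r_Q$ is the side of $Q$, and $aQ$ is the concentric square of side $ar_Q$.

\subsection{Order of vanishing}
\begin{thm}\label{th:order}
If $V\in\mathcal V_\omega$ and $u$ solves \eqref{eq:sch}, then the order of vanishing of $u$ is everywhere at most $C\Lambda(h)/h$.
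\end{thm}

This follows from Theorem \ref{th:dp}(ii) and the next lemma, used on a square of side $ch$. For smooth potentials the length estimate in the lemma is due to Roy-Fortin \cite{R}.

\begin{lem}\label{le:local}
There are absolute constants $c,C>0$ with the following property. Let $Q$ be a unit square, and let $u\not\equiv0$ be a real solution of $\Delta u=\nu u$ near $3Q$ with $|\nu|\le c$ and $\sup_{3Q}|u|\le e^n\sup_Q|u|$. Then both $\mathcal H^1(\{u=0\}\cap Q)$ and the order of vanishing of $u$ at any point of $Q$ are at most $C(1+n)$.
\end{lem}

\begin{proof}
For small $c$ there is a solution $u_0$ on $3Q$ with $\frac12\le u_0\le2$ and $|\nabla u_0|\le1$. Put $v=u/u_0$. Then $|\bar\partial\partial v|\le C|\partial v|$. Hence $\partial v=e^fH$, where $H$ is holomorphic and $f$ is the Cauchy transform of a bounded function on $3Q$. In particular $\|f\|_{L^\infty}+\|\nabla f\|_{L^2}\le C$.

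We may assume that $v$ has a zero in $Q$, so that $\sup_Q|v|\le C\sup_Q|\nabla v|$. With the interior gradient estimate this gives $\sup_{\frac52Q}|H|\le Ce^n\sup_Q|H|$. By Jensen's formula and the Riesz decomposition of $\log|H|$, the number of zeros of $H$ in $2Q$ and the integral $\int_{2Q}|H'/H|$ are at most $C(1+n)$. This bounds the order of vanishing. It also shows that $X=\nabla v/|\nabla v|$ has norm at most $C(1+n)$ in $W^{1,1}(2Q)$.

Let $\chi\ge0$ be a cut-off supported inside $2Q$ and equal to $1$ near $Q$. Then
\[
\frac1\epsilon\int_{\{|v|<\epsilon\}}\chi|\nabla v|=-\int\max\big(-1,\min(1,v/\epsilon)\big)\Div(\chi X)\le C(1+n).
\]
Let $\epsilon\to0$. Since $v$ is $C^1$ and has finitely many critical points in $2Q$, the length estimate follows.
\end{proof}

\subsection{Nodal set: upper bounds}
\begin{thm}\label{th:nodal}
If $V\in\mathcal V_\omega$ and $u\not\equiv0$ is a real solution of \eqref{eq:sch}, then
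\[ \mathcal H^1(\{u=0\})\le C\Lambda(h)/h, \]
where $C$ depends only on $(M,g)$ and $\omega$.
\end{thm}

We work with \eqref{eq:loc} on the square $Q_*$ of side $\frac14$ centered at $0$. Fix a dyadic number $\ell$, comparable to $1/N_0$, so small that Lemma \ref{le:local} applies to squares of side $\ell$. A dyadic subsquare of $Q_*$ is \emph{admissible} if its side is at least $\ell$. By \eqref{eq:small},
\begin{equation}\label{eq:sum}
\sum_{r\text{ dyadic},\ \ell\le r\le1}\varepsilon_N(r)\le C(N_0/N)^{1/2},\qquad N\ge N_0 .
\end{equation}
The growth rate of $u$ on $Q$ relative to a slope $p$ is
\[
D(Q,p)=\frac1{r_Q}\Big(\sup_{3Q}(\Phi-p\cdot x)-\sup_Q(\Phi-p\cdot x)\Big),\qquad D(Q)=D(Q,0).
\]
Clearly $D(Q)\le D(Q,p)+3|p|$. We shall show that the mean of $D(Q)$ over the squares of side $\ell$ is $O(N_0)$.

Consider a sequence of solutions of \eqref{eq:loc}, in which $h$ and $W$ may vary. Take admissible squares with centers $x_j$ and sides $r_j$, and numbers $N_j$ with $N_j/N_0(h_j)\to\infty$. Take also $p_j,t_j$ of one of two kinds:
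\[
\text{(a) }p_j=0,\ t_j=1;\qquad\text{(b) }|p_j|=N_j,\quad t_j\to0,\quad\varepsilon_{N_j}(r_j)/t_j\to0 .
\]
Let $\mathsf Q$ be the unit square centered at $0$, and define
\[
S_j(y)=\frac{\Phi_j(x_j+r_jy)-r_jp_j\cdot y-c_j}{t_jN_jr_j},
\]
with $c_j$ chosen so that $\sup_{3\mathsf Q}S_j=0$. By the compactness of $\Gamma$-convergence we may pass to a subsequence that converges to an upper semicontinuous $S:3\mathsf Q\to[-\infty,0]$ in the following sense: $\limsup S_j(y_j)\le S(y)$ whenever $y_j\to y$, and for each $y$ there are $y_j\to y$ with $S_j(y_j)\to S(y)$.

\begin{lem}\label{le:sub}
In the interior of $3\mathsf Q$, the limit $S$ is subharmonic or identically $-\infty$.
\end{lem}

\begin{proof}
Otherwise $S-\chi$ has a finite strict local maximum at an interior point $y_0$, for some quadratic polynomial $\chi$ with $\Delta\chi<0$ and nondegenerate Hessian.

We can arrange that $\nabla\chi(y_0)\ne0$. Indeed, suppose that $\chi(y)=\chi_2(y-y_0)$ with $\chi_2$ a quadratic form. For $z$ near $y_0$, the maximum of $S(y)-\chi_2(y-z)$ over a fixed small disc about $y_0$ is attained at an interior point $y_z$. If $y_z\ne z$ for some $z$, we use this local maximum instead. If $y_z=z$ for all $z$, then $S(y)-S(z)\le\chi_2(y-z)$ for all $y,z$ near $y_0$. Exchanging $y$ and $z$ gives $\chi_2\ge0$, which is impossible.

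Write $\chi=\varphi-k|y-y_0|^2$ with $\varphi$ harmonic and $k>0$. Take $y_j\to y_0$ with $S_j(y_j)\to S(y_0)$, and fix a small $s>0$. Apply \eqref{eq:mp} at $x_j+r_jy_j$, with radius $sr_j$, to the weight
\[ p_j\cdot x+t_jN_jr_j\,\varphi\big((x-x_j)/r_j\big). \]
Its gradient at that point is comparable to $N_j$. In both cases (a) and (b) the error terms in \eqref{eq:mp} are $o(t_jN_jr_j)$. In the limit we get $0\le-ks^2/4$, a contradiction.
\end{proof}

A first consequence is that for every $L$ there is $C_L\ge1$ such that, for admissible $Q$ and any square $Q'$,
\begin{equation}\label{eq:nb}
3Q'\subset3Q,\quad r_{Q'}\ge r_Q/L\quad\Longrightarrow\quad D(Q')\le C_L\max(D(Q),N_0).
\end{equation}
Indeed, if this failed with $C_L=j^2$, we could use case (a) with $N_j=j\max(D(Q),N_0)$. The limit would be finite at a point of $\mathsf Q$ and equal to $-\infty$ on an open set.

\begin{lem}\label{le:step}
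There is a constant $C_0$, and for each power of two $L\ge2$ a number $\kappa_L\in(0,1)$, with the following property. Let $Q$ be admissible, $N\ge N_0/\kappa_L$ and $D(Q,p)\le tN$. Assume either that $p=0$ and $t=1$, or that $|p|=N$ and $\varepsilon_N(r_Q)/\kappa_L\le t\le\kappa_L$. Then each dyadic $Q'\subset Q$ of side $r_Q/L$ can be given a slope $p'$ so that
\begin{gather*}
\Av_{Q'}D(Q',p')\le C_0L^{-1/2}tN,\\
\Av_{Q'}\Big(|p'-p|+\max_{Q'\subset P\subset Q}D(P,p)\Big)^{3/2}\le(C_0tN)^{3/2}.
\end{gather*}
The averages are over the $L^2$ squares $Q'$, and $P$ ranges over dyadic squares.
\end{lem}

\begin{proof}
Counterexamples with $\kappa_L\to0$ would have a subharmonic limit $S\le0$ with $\sup_{\mathsf Q}S\ge-1$. By the Riesz decomposition, $\nabla S$ is on $\frac52\mathsf Q$ the sum of a field with $C^1$ norm at most $C$ and the convolution of $y/|y|^2$ with a measure of mass at most $C$. Hence $\|\nabla S\|_{L^{3/2}(\frac52\mathsf Q)}\le C$. Let $\xi'$ be the mean of $\nabla S$ on $4Q'$. The same decomposition shows that the mean of $|\nabla S-\xi'|$ on $4Q'$, averaged over $Q'$, is at most $CL^{-1}\log L$.

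Let $P$ be a proper dyadic subsquare of $\mathsf Q$, let $P_j=x_j+r_jP$, and let $\xi\in\mathbb R^2$. The submean property and the Poincar\'e inequality give
\begin{align*}
\limsup_j\frac{D(P_j,p_j+t_jN_j\xi)}{t_jN_j}
&\le\frac1{r_P}\Big(\sup_{3P}(S-\xi\cdot y)-\sup_{{\rm int}\,P}(S-\xi\cdot y)\Big)\\
&\le\frac C{|P|}\int_{4P}|\nabla S-\xi| .
\end{align*}
Take $p'=p_j+t_jN_j\xi'$. With $\xi=\xi'$ we get the first inequality for large $j$. With $\xi=0$ and the Hardy--Littlewood maximal theorem we get the second. The resulting $C_0$ is absolute, so we have a contradiction.
\end{proof}

Call $x\in Q$ \emph{$N$-good in $Q$} if $D(P)\le N$ for all admissible $P$ with $x\in P\subset Q$. We ignore the null set of grid lines. The next lemma says that a large, well defined slope persists to all smaller scales at most points.

\begin{lem}\label{le:stay}
There is $C_5\ge1$ such that for every $\beta>0$ the following holds with some $\kappa=\kappa(\beta)\in(0,1)$. If $Q\subset Q_*$ is dyadic, $|p|\ge N_0/\kappa$ and $D(Q,p)\le\kappa|p|$, then all points of $Q$ outside a set of area $\beta|Q|$ are $C_5|p|$-good in $Q$.
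\end{lem}

\begin{proof}
Fix $L$ with $C_0L^{-1/2}\le\frac12$ and put $N=|p|$. Pick $x\in Q$ uniformly at random, and let $Q_k\ni x$ be the dyadic square of side $r_k=L^{-k}r_Q$. Starting from $p_0=p$, we define slopes $p_k$ and write $D_k=D(Q_k,p_k)$. We continue as long as $Q_k$ is admissible and
\begin{equation}\label{eq:stop}
|p_k-p|\le N/2,\qquad D_k\le\kappa_LN/4 .
\end{equation}
Put $e_k=2N\varepsilon_N(r_k)/\kappa_L$. By \eqref{eq:sum}, the sum of the $e_k$ over admissible scales is at most $C\sqrt\kappa N$. So for small $\kappa$, Lemma \ref{le:step} applies to $(Q_k,p_k)$ with $t|p_k|=D_k+e_k$, and it defines $p_{k+1}$. Conditionally on $Q_k$,
\[
\mathbb E\,D_{k+1}\le\tfrac12(D_k+e_k),\qquad\mathbb E\,|p_{k+1}-p_k|\le C_0(D_k+e_k).
\]
Summing over all steps that are performed, we get
\[ \mathbb E\sum_kD_k+\mathbb E\sum_k|p_{k+1}-p_k|\le C\sqrt\kappa N . \]
By Markov's inequality, the probability that \eqref{eq:stop} ever fails is at most $C\sqrt\kappa\le\beta$. If it never fails, then $D(Q_k)\le5N$ for all admissible $Q_k$. The intermediate dyadic squares are covered by \eqref{eq:nb}.
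\end{proof}

Where the growth rate is small, \eqref{eq:mp} gives no information, and the rate may rise again at a smaller scale. To control this, let $\pi(N,N')$ be the supremum, over admissible $Q$ with $D(Q)\le N$, of the proportion of $Q$ that is not $N'$-good in $Q$.

\begin{lem}\label{le:ret}
There are $C_6>1$ and $c>0$ such that $\pi(N,C_6^kN)\le(1-c)^k$ for all $N\ge C_6N_0$ and $k\ge1$.
\end{lem}

\begin{proof}
We first show that a rise of the growth rate produces a well defined slope nearby. More precisely, there is $L_1$ with the following property. Let $P$ be admissible with dyadic parent $\hat P\subset Q_*$, and suppose that
\[ D(\hat P)\le N_1<D(P),\qquad N_1\ge L_1N_0. \]
Then there are a dyadic square $P'\subset4P$ and a slope $p$ with
\begin{equation}\label{eq:near}
r_{P'}\ge r_P/L_1,\qquad N_1/L_1\le|p|\le L_1N_1,\qquad D(P',p)\le\kappa(\tfrac12)|p| .
\end{equation}
To see this, take counterexamples with $L_1\to\infty$ and form the limit $S$ of kind (a) on the squares $\hat P$, normalized by $N_1$. After rescaling we may assume that $P$ is fixed. The limit is subharmonic near $4P$, since $5P\subset3\hat P$. Its supremum on $3P$ exceeds its supremum on the interior of $P$, so it is not constant inside $4P$. Hence $\nabla S$ has a Lebesgue point there with a value $\xi\ne0$. As in the proof of Lemma \ref{le:step}, a small dyadic square about that point and $p=N_1\xi$ satisfy \eqref{eq:near} far along the sequence. This is a contradiction.

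Now let $D(Q)\le N$, with $N/N_0$ large, and put $N_1=C_{32}N$, where $C_{32}$ is the constant in \eqref{eq:nb} for $L=32$. Consider the maximal admissible squares $P\subset Q$ with $D(P)>N_1$. Their sides are less than $r_Q/32$. If they cover at most half of $\frac12Q$, then one eighth of $Q$ is $N_1$-good. Otherwise Vitali's lemma selects some of them, of total area at least $c|Q|$, such that the squares $4P$ are disjoint and contained in $Q$.

For each selected $P$ take $P'$ as in \eqref{eq:near}. By Lemma \ref{le:stay}, half of $P'$ is $CN$-good in $P'$. These points are also $CN$-good in $Q$. Indeed, let $P''$ be dyadic with $P'\subset P''\subset Q$, and let $\tilde P$ be the ancestor of $P$ with side $\min(r_Q,4\max(r_P,r_{P''}))$. Then $3P''\subset3\tilde P$, and $D(\tilde P)\le N_1$ by the maximality of $P$. So \eqref{eq:nb} gives $D(P'')\le CN$.

We have shown that $\pi(N,CN)\le1-c$. By \eqref{eq:nb}, the maximal squares with $D>CN$ satisfy $D\le C_6N$ for a suitable $C_6$. The lemma follows by iteration.
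\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nodal}]
We claim that for every $a\ge1$ there is $T(a)$ such that
\begin{equation}\label{eq:gl}
\pi(N,aN)\le Ca^{-3/2}\qquad\text{for }N\ge T(a)N_0,
\end{equation}
with $C$ independent of $a$. Put $\beta=a^{-3/2}$ and $\kappa=\kappa(\beta)$. By Lemma \ref{le:ret} there is $\tau>0$ such that $\pi(4\tau N,N)\le\beta$ whenever $N/N_0$ is large. Choose $L$ with $C_0L^{-1/2}\le\beta\kappa\tau$. Let $D(Q)\le N$ and apply Lemma \ref{le:step} with $p=0$. All but a proportion $C\beta$ of the squares $Q'$ satisfy
\[
|p'|+\max_{Q'\subset P\subset Q}D(P)\le aN/C_5,\qquad D(Q',p')\le\kappa\tau N .
\]
Consider such a square. If $|p'|\ge\tau N$, we apply Lemma \ref{le:stay}. If $|p'|<\tau N$, then $D(Q')\le4\tau N$ and we use the choice of $\tau$. In both cases all but a proportion $\beta$ of $Q'$ is $aN$-good in $Q$. This proves \eqref{eq:gl}.

Let $D^*(x)$ be the maximum of $D(Q)$ over admissible $Q\ni x$. Theorem \ref{th:dp} gives $D(Q_*)\le CN_0$. So for large $N/N_0$, the maximal squares with $D>N$ satisfy $D\le C_7N$ by \eqref{eq:nb}. Applying \eqref{eq:gl} to them, we get
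\[ |\{D^*>aC_7N\}|\le Ca^{-3/2}\,|\{D^*>N\}| . \]
Fix $a$ with $Ca^{-3/2}\le(2aC_7)^{-1}$. Summing a geometric series gives $\int_{Q_*}D^*\le CN_0$. Finally, by Lemma \ref{le:local},
\[
\mathcal H^1(\{u=0\}\cap Q_*)\le C\sum_{r_Q=\ell}\ell\,\big(1+\ell D(Q)\big)\le\frac C\ell+C\int_{Q_*}D^*\le CN_0 .
\]
Finitely many squares $Q_*$ cover $M$.
\end{proof}

\section{Sharpness of the Estimates}\label{sec:ex}
In this section $\omega$ is again the original modulus.

\begin{thm}\label{th:ex}
Suppose that $\int_0^1\omega(t)\,dt/t=\infty$. There are $c>0$ and a nonempty open set $\mathcal U\subset M$ with the following properties.\\
(i) For every small $h$ there are a smooth $V\in\mathcal V_\omega$ and a real solution $u\not\equiv0$ of \eqref{eq:sch} with $E=0$ such that
\begin{equation}\label{eq:ex}
\mathcal H^1(\{u=0\})\ge c\Lambda(h)/h,\qquad\sup_{\mathcal U}|u|\le e^{-c\Lambda(h)/h}\sup_M|u| .
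\end{equation}
Moreover $u$ vanishes at some point to order at least $c\Lambda(h)/h$.\\
(ii) There is a single $V\in\mathcal V_\omega$ for which \eqref{eq:sch} has nonzero real solutions satisfying \eqref{eq:ex} along sequences $h_j\to0$, $E_j\to0$.
\end{thm}

\subsection{Two local constructions}
The first lemma turns a complex phase into a real solution. The second removes a pole. In both, the constants in the conclusion depend only on those in the hypotheses.

\begin{lem}\label{le:phase}
Let $G=\phi+i\theta$ be smooth and defined modulo $2\pi i$, and put $Z=e^{-G}\Delta e^G$. Suppose that, for some $\lambda\ge1$ and $\tau\le1$,
\[
|\nabla\theta|\ge c\lambda,\quad\|\nabla G\|_{C^3}\le C\lambda,\quad\|\Re Z\|_{C^1}\le C\tau\lambda^2,\quad\|\Im Z\|_{C^3}\le C\tau\lambda .
\]
Then there are smooth real functions $U,\nu$ with $\Delta U=\nu U$ and $\|\nu\|_{C^1}\le C\tau\lambda^2$. Off the support of $Z$ we have $U=\Re e^G$ and $\nu=0$.
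\end{lem}

\begin{proof}
Put $\beta=\Im Z/(2|\nabla\theta|^2)$, $f=\frac12\beta\sin2\theta$ and $U=e^{\phi+f}\cos\theta$. Then
\[ 2\nabla(\phi+f)\cdot\nabla\theta+\Delta\theta=2\cos\theta\,\big(\Im Z\cos\theta+\nabla\beta\cdot\nabla\theta\,\sin\theta\big). \]
Therefore $\Delta U=\nu U$ with
\[
\nu=\Re Z+2\nabla\phi\cdot\nabla f+|\nabla f|^2+\Delta f-\Im Z\sin2\theta-2\nabla\beta\cdot\nabla\theta\,\sin^2\theta .
\]
The estimate follows from $\|\beta\|_{C^3}\le C\tau/\lambda$ and $|\nabla^jf|\le C\tau\lambda^{j-1}$ for $j\le3$.
\end{proof}

\begin{lem}\label{le:cap}
Let $F$ be meromorphic in the unit disc, with $F'/F=-p/\zeta+f$, $p\ge1$ and $|f|\le Cp$. Then there are smooth real functions $U,\nu$ with $\Delta U=\nu U$ and $\|\nu\|_{C^1}\le Cp^2$, such that $U=\Re F$ and $\nu=0$ for $|\zeta|\ge\frac12$.
\end{lem}

\begin{proof}
We have $F=aw^{-p}$, where $w=\zeta\exp(-p^{-1}\int_0^\zeta f)$ is a conformal coordinate, with uniform bounds, on a disc of fixed radius. Fix a small $s_0$ and a smooth $\chi$ on $(0,\infty)$, equal to $\log s$ near $0$ and to $-\log s$ for $s\ge s_0$. On $\{|w|\le s_0\}$ put $U=e^{p\chi(|w|)}\Re(ae^{-ip\arg w})$. With $s=|w|$,
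\[ \Delta_wU=\big(p^2(\chi'^2-s^{-2})+p(\chi''+\chi'/s)\big)U, \]
and the coefficient vanishes near $0$ and for $s\ge s_0$.
\end{proof}

\subsection{A solution concentrated on a circle}
We shall use two simple facts. A function with $|W|\le\omega(d)$ and $|\nabla W|\le\omega(d)/d$ for some $d$ has modulus of continuity $2\omega$. A sum of functions with disjoint supports, each with modulus $\omega$, has modulus $2\omega$.

\begin{prop}\label{pr:ring}
Suppose that $\int_0^1\omega(t)\,dt/t=\infty$, and fix $\alpha_0>0$. For every small $h$ there are an integer $N$ comparable to $\Lambda(h)/h$ and smooth real functions $U,W$ on $\mathbb C$ with $h^2\Delta U=WU$, such that the following holds. The potential $W$ has modulus $\alpha_0\omega$ and is supported in an annulus that shrinks to the unit circle as $h\to0$. Off this annulus $U=\Re\mathcal F$, where $\mathcal F$ is holomorphic and has a zero of order $N$ at $0$. Locally uniformly,
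\begin{equation}\label{eq:F}
\frac{z\mathcal F'}{N\mathcal F}\to1\ \text{ in }|z|<1,\qquad\frac{z\mathcal F'}{N\mathcal F}\to-1\ \text{ in }|z|>1 .
\end{equation}
\end{prop}

\begin{proof}
It suffices to obtain the modulus $C\omega$, since we can then use the result for a constant multiple of $h$. Fix $\chi\in C_0^\infty((\frac12,1))$ with $0\le\chi\le1$ and $2c_0:=\int\chi(s)\,ds/s>0$. Let $L$ be a large absolute integer. Put
\[ K=\lfloor c_1\Lambda(h)\rfloor,\qquad m=K^4,\qquad I=K^3,\qquad d_k=m^{-1}L^{-1-5k}, \]
where $c_1$ is small depending on $L$. Note that $K\to\infty$ as $h\to0$.

\smallskip
\emph{Step 1: scales.} Let $\omega_k=\omega(d_k^2)$, $K_0=K$, and
\[ \tau_k=\omega_k/K_k^2,\qquad K_{k+1}^2=K_k^2-c_0\omega_k=(1-c_0\tau_k)K_k^2 . \]
Stop at the first $n$ with $\tau_n>1/L$. Such an $n\ge1$ exists because $\sum\omega_k=\infty$. Since $c_0\sum_{k<n}\omega_k\le K^2$,
\[ \int_{d_n^2}^1\omega(t)\frac{dt}t\le C\log K+CK^2<\int_h^1\omega(t)\frac{dt}t \]
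if $c_1$ is small. Thus $d_n^2>h$.

The discs of generation $0$ have radius $d_0$ and centers $e^{(q+2\pi il)/m}$, for integers $|q|\le I$ and $0\le l<m$. Those with $q=0$ are called central and have no children. Every other disc $B=B(c_B,d_k)$ of generation $k<n$ has $L^6$ children of radius $d_{k+1}$. Their centers form an $L^3\times L^3$ grid of mesh $Ld_{k+1}$ centered at $c_B$, so the children lie in $B(c_B,d_k/L)$. We make the whole family invariant under rotation by $2\pi/m$. The \emph{collar} of a disc with children is $\{d_k/4<|\zeta-c_B|<2d_k\}$.

\smallskip
\emph{Step 2: a rational function.} Let $\mathcal P$ be the set of centers of generation $n$. Put $J=L^{6n}$, $A_0=L^8$, $n_0=mJ(I+A_0)$, and
\[ F_0(\zeta)=\zeta^{n_0}(\zeta^m-1)^{-2A_0J}\prod_{a\in\mathcal P}(\zeta-a)^{-1}. \]
We have $d_n^{-1}\le n_0\le d_n^{-2}<h^{-1}$. Let $p=\lfloor K/(hn_0)\rfloor$, $F=F_0^p$ and $N=pn_0$, so that $K/(2h)\le N\le K/h$. Write $\zeta=e^{\xi/m}$ and $a=e^{\xi_a/m}$. Grouping the poles into orbits of the rotation, we find
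\begin{equation}\label{eq:coth}
\frac{\zeta F_0'}{F_0}=-mJA_0\coth\frac\xi2-\frac m2\sum_a\coth\frac{\xi-\xi_a}2,
\end{equation}
where $a$ runs over the points of $\mathcal P$ in the discs with $l=0$. In particular $F$ satisfies \eqref{eq:F}.

Let $B^0$ be the disc of generation $0$ with indices $(q,0)$. On $2B^0$ we have $\xi=q+O(1/L)$. For $a$ in the disc with index $q'\ne q$, the hyperbolic cotangent in \eqref{eq:coth} equals ${\rm sgn}(q-q')+O(e^{-|q-q'|})$. Hence on $2B^0$,
\begin{equation}\label{eq:logder}
\frac{F_0'}{F_0}=-\frac{mJ}\zeta\Big(q+A_0\coth\frac\xi2+O(1)\Big)-\sum_{a\in\mathcal P\cap B^0}\frac1{\zeta-a}.
\end{equation}
On any collar in $2B^0$, the last sum is bounded by $\sum_jL^{6(n-j)}/d_{j+1}\le2L^6mJ$. The same bound holds on a disc of generation $n$ if its own center is omitted. By \eqref{eq:logder} and the symmetry, we conclude the following.
\begin{itemize}
\item On each collar, $pmJ\le|F'/F|\le CN$, and $\arg(F'/F)$ stays within $C/L$ of a constant, with $C$ absolute.
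\item On a disc $B$ of generation $n$, $F'/F=-p/(\zeta-c_B)+O(N)$.
\item On a central disc $B$, $F'/F=-2pA_0J/(\zeta-c_B)+O(pA_0Jm)$.
\end{itemize}

\smallskip
\emph{Step 3: a quasiconformal map that enlarges the discs.} Put $\mathbf e=\overline{(F'/F)}/(F'/F)$. On each collar of generation $k$, write $\zeta=c_B+d_kse^{i\alpha}$ and define
\[ \mu=t\,\mathbf e,\qquad t=-\tau_k\chi(s)\Re(\mathbf e\,e^{-2i\alpha}). \]
Let $\mu=0$ elsewhere. Let $\Psi$ be the diffeomorphism of $\mathbb C$ with $\bar\partial\Psi=\mu\,\partial\Psi$, $\Psi(0)=0$ and $\Psi(\zeta)=\zeta+O(1)$ at infinity. For its existence, and for the compactness and regularity properties used below, see \cite{AIM}. The support of $\mu$ shrinks to the unit circle, so $\Psi$ tends to the identity as $h\to0$. Thus $\mathcal F=F\circ\Psi^{-1}$ satisfies \eqref{eq:F}.

For a disc $B$ of generation $k$ let $R_B=\max_{\partial B}|\Psi-\Psi(c_B)|$. We claim that
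\begin{equation}\label{eq:expand}
R_B\ge c\,d_kK/K_k .
\end{equation}
We use the length--area method, as in \cite{R-W}. Take polar coordinates $(r,\alpha)$ about $c_B$. Then $|\partial_r\Psi|^2$ equals the Jacobian of $\Psi$ times $\mathcal D=|1+\mu e^{-2i\alpha}|^2/(1-|\mu|^2)$. For large $T$, the image of each radial segment $d_k\le r\le T$ crosses the annulus about $\Psi(c_B)$ with radii $R_B$ and $T-O(1)$. The Cauchy--Schwarz inequality in the logarithmic metric of that annulus gives
\[ \log\frac{T-O(1)}{R_B}\le\frac1{2\pi}\int_0^{2\pi}\!\!\int_{d_k}^T\mathcal D\,\frac{dr}r\,d\alpha . \]
Letting $T\to\infty$, we obtain the area integral estimate
\[
\log\frac{R_B}{d_k}\ge-\frac1\pi\int_{\mathbb C\setminus B}\Big(\Re\frac{\mu}{(\zeta-c_B)^2}+\frac{C|\mu|^2}{|\zeta-c_B|^2}\Big).
\]
There are three kinds of contributions to the right side, and in estimating them $C$ is absolute.

The collar of the ancestor of generation $j<k$ contributes at least $(2c_0-C/L)\tau_j$. This is because $\mathbf e$ is constant there up to $C/L$, the point $c_B$ is within $d_j/L$ of the center, and $\tau_j\le1/L$.

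On any disc of generation $j$ we have $\int|\mu|\le Cd_j^2\sum_{j\le j'<n}L^{-4(j'-j)}\tau_{j'}$. For $1\le j\le k$, consider the siblings of the disc of generation $j$ that contains $B$. The sum of their inverse squared distances from $c_B$ is at most $C(Ld_j)^{-2}\log L$. Summed over $j$, their contribution is at most $CL^{-1}(1+\sum_{j<k}\tau_j)$ in absolute value.

In the same way, the other discs of generation $0$ contribute at most $C\log m\sum_{j<n}L^{-4j}\tau_j$ in absolute value. This is bounded, because $\tau_j\le C(j+1)/K^2$ for $j<n$.

For large $L$ we get $\log(R_B/d_k)\ge c_0\sum_{j<k}\tau_j-C$. Since $K/K_k=\prod_{j<k}(1-c_0\tau_j)^{-1/2}$, this proves \eqref{eq:expand}. From now on $L$ is fixed.

\smallskip
\emph{Step 4: the potential.} The maps $\Psi_B(\zeta)=(\Psi(c_B+d_k\zeta)-\Psi(c_B))/R_B$ lie in a compact family of quasiconformal homeomorphisms of $\mathbb C$. If $B$ has no children, $\Psi_B$ is conformal for $|\zeta|<2$. If $B$ has children, the Cauchy estimates for $\log(F'/F)$ on the collar show that the Beltrami coefficient of $\Psi_B$ is $O(\tau_k)$ in every $C^j$ norm on $\frac14<|\zeta|<2$. By elliptic regularity and compactness, $\Psi_B$ then has bounded derivatives of each order, and Jacobian bounded below, on $\frac13\le|\zeta|\le\frac32$.

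On the image of this last annulus under $\Psi_B$, let $G=\phi+i\theta$ be $\log F$ expressed in the new variable. Since $t$ is real and
\[ (F'/F)(d\zeta+\mu\,d\bar\zeta)=(1+t)\,d\phi+i(1-t)\,d\theta, \]
we have $(1-t)\nabla\theta=i(1+t)\nabla\phi$ in that variable. In particular $\nabla\phi\cdot\nabla\theta=0$. Let $\lambda$ be the value of $d_k|F'/F|$ at a point of $\partial B$, so that $1\le\lambda\le Cd_kK/h$. The relation between the gradients gives $|\nabla\phi|^2-|\nabla\theta|^2=O(\tau_k\lambda^2)$ and $\Delta G=O(\tau_k\lambda)$, with all derivatives. So Lemma \ref{le:phase} applies with $\tau=\tau_k$. In the variable $z=\Psi(\zeta)$ it gives a potential $W$ which, by \eqref{eq:expand}, satisfies
\[ |W|\le Ch^2\tau_k\lambda^2R_B^{-2}\le C\tau_kK_k^2\le C\omega(d_k),\qquad|\nabla W|\le C\omega(d_k)/d_k . \]

At a pole $a\in\mathcal P$ we use Lemma \ref{le:cap} on $B(a,1/n_0)$. There $|\Psi'|\ge cK/K_n$ by \eqref{eq:expand}, and $|\Psi''/\Psi'|\le Cn_0$. As $\tau_n>1/L$, the resulting potential satisfies
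\[ |W|\le Ch^2N^2K_n^2/K^2\le CK_n^2\le C\omega(d_n^2),\qquad|\nabla W|\le C\omega(d_n^2)/d_n^2 . \]
On a central disc $|\Psi'|\ge c$, and Lemma \ref{le:cap} gives
\[ |W|\le C(hpJm)^2\le CK^2/I^2=C/m\le C\omega(d_0),\qquad|\nabla W|\le C\omega(d_0)/d_0 . \]
These modifications of $\Re\mathcal F$ have disjoint supports, and $\Re\mathcal F$ is harmonic elsewhere. So the total potential has modulus $C\omega$.
\end{proof}

\subsection{Proof of Theorem \ref{th:ex}}
Fix an isothermal chart containing $\{|z|\le6\}$, with $g=\varrho|dz|^2$, and let $\mathcal U=M\setminus\{|z|\le3\}$. We describe one stage of an induction. Let $\frac12\le a<1$ and let $V_0$ be smooth and supported in $\{|z|<a\}$. Put $W_0=\varrho V_0$ and choose radii
\[ a<a_1<a_2<r<b_1<b_2<1 . \]
Take $U,W,\mathcal F,N$ from Proposition \ref{pr:ring}, with $\alpha_0$ small, rescaled to the circle $|z|=r$.

\smallskip
\emph{An exact solution on $M$.} The operator $\mathcal T=(-\Delta)^{-1}W_0$ on $H_0^1(B_1)$ is self-adjoint and Hilbert--Schmidt. So it has $O(h^{-4})$ eigenvalues of modulus at least $h^2$, and there are arbitrarily small $h$ with $\|(h^2+\mathcal T)^{-1}\|\le Ch^{-6}$. For such $h$ solve
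\[ (h^2\Delta-W_0)v=W_0\Re\mathcal F,\qquad v\in H_0^1(B_1). \]
The function $v$ is harmonic for $|z|>a$. By \eqref{eq:F}, $v/\mathcal F$ and its derivatives are exponentially small in $N$ on $a_1\le|z|\le a_2$.

Next let $\chi_0$ be a cut-off equal to $1$ for $|z|\le4$ and supported in $|z|<5$. On $M\setminus\{|z|\le\frac14\}$ solve the Dirichlet problem $\Delta_gv'=-[\Delta_g,\chi_0]\Re\mathcal F$. Then $|v'|\le CN\sup_{4\le|z|\le5}|\mathcal F|$, and $v'$ is harmonic for $\frac14<|z|<4$. So $v'/\mathcal F$ and its derivatives are exponentially small on $b_1\le|z|\le2$.

Define
\[
u=\begin{cases}\Re\mathcal F+v&\text{for }|z|\le a_1,\\ U&\text{for }a_2\le|z|\le b_1,\\ \chi_0\Re\mathcal F+v'&\text{on }M\setminus\{|z|<b_2\}.\end{cases}
\]
On the two remaining annuli apply Lemma \ref{le:phase} to $G=\log(\mathcal F+\chi_1v)$ and $G=\log(\mathcal F+\chi_2v')$, where $\chi_1,\chi_2$ are the appropriate cut-offs. Here $\lambda=N$ and $\tau$ is exponentially small. We obtain a solution of $(-h^2\Delta_g+V_0+V_1)u=0$ on $M$. The new potential $V_1$ is smooth and supported in $a<|z|<1$. If $\alpha_0$ is small, depending only on the chart and $\omega$, and $h$ is small, then $|V_1|\le\frac12$ and $V_1$ has modulus $\omega/4$. By \eqref{eq:F},
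\begin{equation}\label{eq:open}
|u-\Re\mathcal F|<|\mathcal F|\ \text{ on }1\le|z|\le2,\qquad\sup_{\mathcal U}|u|<2^{-N}\sup_M|u| .
\end{equation}
On each circle $|z|=s$ with $1\le s\le2$, the function $\mathcal F$ has winding number $-N$. By \eqref{eq:open}, $u$ has the sign of $\mathcal F$ wherever $\mathcal F$ is real, so $u$ has at least $2N$ zeros on the circle. Hence \eqref{eq:open} implies \eqref{eq:ex}, with $c$ independent of $a$ and $V_0$.

If $V_0=0$, then $v=0$, every small $h$ is allowed, and $u$ vanishes to order $N$ at $z=0$. This proves (i).

\smallskip
\emph{A fixed potential.} We first make the eigenvalue simple. Take a nonzero smooth $f\ge0$ supported in a small disc inside $\{a<|z|<1\}$ on which $u\ne0$. Put $V_2=u^{-2}\Div_g(u^2\nabla_gf)$. Every real $w$ in the kernel of $P=-h^2\Delta_g+V_0+V_1$ satisfies $\Div_g(u^2\nabla_g(w/u))=0$ on that disc, and so
\[ \int_MV_2w^2=2\int_Mfu^2|\nabla_g(w/u)|^2 . \]
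By unique continuation, this nonnegative form on $\ker P$ vanishes only on multiples of $u$. By analytic perturbation theory \cite{K}, for small $s>0$ the operator $P+sV_2$ has a simple eigenvalue that tends to $0$ with $s$, and an eigenfunction that tends uniformly to $u$. Fix $s$ so small that this eigenvalue lies in $(-h,h)$, the eigenfunction satisfies \eqref{eq:open}, and $V_1+sV_2$ is bounded by $1$ and has modulus $\omega/2$.

Now take $a'<1$ close to $1$. Any potential bounded by $1$ and supported in $a'\le|z|\le1$ is small in $L^2$, and hence small as an operator from $H^2(M)$ to $L^2(M)$. After such a potential is added, the simple eigenvalue remains in $(-h,h)$. Its eigenfunction still satisfies \eqref{eq:open}, because $H^2(M)\subset C(M)$.

Start from $V_0=0$ and repeat the construction indefinitely, each time with $V_0+V_1+sV_2$ and $a'$ in place of $V_0$ and $a$, and with $h$ at most half its previous value. The pieces added at different stages have disjoint supports, so their sum $V$ belongs to $\mathcal V_\omega$. By the previous paragraph, each stage provides a solution of \eqref{eq:sch} for this $V$, with $|E_j|<h_j$, that satisfies \eqref{eq:ex}. This proves (ii).\qed

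\begin{rem}
Theorem \ref{th:nodal} applies in particular to Laplace eigenfunctions of a metric $\varrho g$ whose conformal factor has modulus $\omega$. The potentials of Theorem \ref{th:ex} vanish on an open set and $E_j\to0$. So we do not claim that \eqref{eq:main} is sharp under the additional assumption $V-E\le-c<0$.
\end{rem}

\begin{thebibliography}{LMNN}

\bibitem[AIM]{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[B-C]{B-C} L. Bakri and J.-B. Casteras, \emph{Quantitative uniqueness for Schr\"odinger operator with regular potentials}, Math. Methods Appl. Sci. 37 (2014).

\bibitem[Br]{Br} J. Br\"uning, \emph{\"Uber Knoten von Eigenfunktionen des Laplace--Beltrami-Operators}, Math. Z. 158 (1978).

\bibitem[C]{C} S. Campagne, \emph{Quantitative unique continuation for semiclassical Witten--Schr\"odinger type operator with low regular coefficients}, arXiv:2611.21874.

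\bibitem[D]{D} R.-T. Dong, \emph{Nodal sets of eigenfunctions on Riemann surfaces}, J. Differential Geom. 36 (1992).

\bibitem[D-F]{D-F} H. Donnelly and C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988).

\bibitem[D-F2]{D-F2} H. Donnelly and C. Fefferman, \emph{Nodal sets for eigenfunctions of the Laplacian on surfaces}, J. Amer. Math. Soc. 3 (1990).

\bibitem[G-T]{G-T} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[I-S]{I-S} C. Imbert and L. Silvestre, \emph{Estimates on elliptic equations that hold only where the gradient is large}, J. Eur. Math. Soc. 18 (2016).

\bibitem[J]{J} L. Jin, \emph{Semiclassical Cauchy estimates and applications}, arXiv:1302.5363.

\bibitem[K]{K} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem[K-X]{K-X} I. Kukavica and Q. Xu, \emph{The sharp logarithmic loss in vanishing order for real planar Schr\"odinger equations}, arXiv:2611.33801.

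\bibitem[L]{L} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure}, Ann. of Math. 187 (2018).

\bibitem[L-M]{L-M} A. Logunov and E. Malinnikova, \emph{Nodal sets of Laplace eigenfunctions: estimates of the Hausdorff measure in dimensions two and three}, Oper. Theory Adv. Appl. 261 (2018), 333--344.

\bibitem[LMNN]{LMNN} A. Logunov, E. Malinnikova, N. Nadirashvili and F. Nazarov, \emph{The Landis conjecture on exponential decay}, Invent. Math. 241 (2025).

\bibitem[NPS]{NPS} F. Nazarov, L. Polterovich and M. Sodin, \emph{Sign and area in nodal geometry of Laplace eigenfunctions}, Amer. J. Math. 127 (2005).

\bibitem[O1]{O1} OpenAI, \emph{Sharp nodal length on smooth surfaces}, preprint, 2026, \url{github.com/openai/math}.

\bibitem[O2]{O2} OpenAI, \emph{Smooth counterexamples to Yau's nodal upper bound in dimensions three and four}, preprint, 2026, \url{github.com/openai/math}.

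\bibitem[R-W]{R-W} E. Reich and H. Walczak, \emph{On the behavior of quasiconformal mappings at a point}, Trans. Amer. Math. Soc. 117 (1965).

\bibitem[R]{R} G. Roy-Fortin, \emph{Nodal sets and growth exponents of Laplace eigenfunctions on surfaces}, Anal. PDE 8 (2015).

\bibitem[Sp]{Sp} R. Sperb, \emph{Maximum principles and their applications}, Academic Press, 1981.

\bibitem[V]{V} G. Vodev, \emph{Semiclassical resolvent estimates for H\"older potentials}, arXiv:2002.12853.

\end{thebibliography}
\end{document}
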